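\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\ee}{\mathbf e}
\newcommand{\pp}{\mathfrak p}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mp}{Mp}
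\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Cusp forms of small weight on $\Orth(n,2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
There are no cusp forms on $\Orth(n,2)$ of weight at most the singular weight $n/2-1$. The next weight is that of Siegel modular forms of weight one when $n=3$, and it is governed by the Serre--Stark theorem. This paper goes beyond it by an amount linear in $n$. We prove that every cusp form of integral weight $k\leq 2n/3-1$, on any congruence subgroup, is a sum of an additive lift and of Taylor coefficients of modular forms of singular weight on larger orthogonal groups. We also show that a cuspidal eigenform of arbitrary weight is a sum of such Taylor coefficients as soon as its twist by an elliptic newform has a certain pole. The proofs combine Arthur's classification with the restriction of Klingen Eisenstein series from $\Orth(n+1,2)$.
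\end{abstract}

\maketitle

\section{Introduction}
Holomorphic modular forms on $\Orth(n,2)$ include Siegel and Hermitian modular forms of degree two as the cases $n=3$ and $n=4$. They occur as denominators of generalized Kac--Moody algebras \cite{Bor95}, and they control the birational geometry of moduli spaces of K3 surfaces \cite{GHS07}. In both subjects the forms of weight below $n$ play a central role. In this range Poincar\'e series diverge, and the usual dimension formulas do not apply.

Let $V$ be a rational quadratic space of signature $(n,2)$ with $n\geq 3$. We assume that $V$ contains an isotropic plane, which is automatic for $n\geq 5$. Let $\mathcal A(V)$ be one of the two components of
$$
\{Z\in V\otimes\CC:\ (Z,Z)=0,\ (Z,\bar Z)<0\},
$$
and let $\SO^+(V)$ be its stabilizer in $\SO(V)$. A \emph{modular form} of weight $k\in\ZZ$ is a holomorphic function on $\mathcal A(V)$ which is homogeneous of degree $-k$ and invariant under an arithmetic subgroup $\Gamma$ of $\SO^+(V)$. We call $\Gamma$ a \emph{congruence subgroup} if it contains the discriminant kernel, in $\SO^+(V)$, of some even lattice in $V$. A non-constant modular form has weight at least $n/2-1$. Forms of weight $n/2-1$ are called \emph{singular}, and their Fourier coefficients are supported on isotropic vectors.

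There are two linear constructions of forms of small weight. The first is the theta lift of Oda, Rallis--Schiffmann, Gritsenko and Borcherds \cite{Oda77,RS81,Gri94,Bor98}. For $k\geq2$ it takes an elliptic cusp form of weight $k+1-n/2$ for the Weil representation attached to an even lattice in $V$ to a modular form of weight $k$. We call the resulting forms, for all lattices in $V$, \emph{additive lifts}. They form a vector space.

The second starts from a positive-definite rational space $K$, a singular form $\Phi$ of weight $w$ on $V\oplus K$, and a harmonic polynomial $P$ on $K$ which is homogeneous of degree $j$. If $c(\cdot)$ denotes the Fourier coefficients of $\Phi$ at a cusp of $V$, then
\begin{equation}\label{eq:pullback}
\Phi_P(z)=\sum_{T}\Big(\sum_{\substack{x\in K\\ (x,x)=-(T,T)}}P(x)\,c(T+x)\Big)\,\ee\big((T,z)\big),\qquad \ee(t)=e^{2\pi i t},
\end{equation}
is a modular form of weight $w+j$ on $V$. We call it a \emph{harmonic pullback} of $\Phi$. This is a special case of the higher pullbacks of Williams \cite{Wil21}. The best known examples are the quasi-pullbacks of the Borcherds form $\Phi_{12}$ on $\Orth(26,2)$ used in \cite{GHS07}.

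Earlier work on this circle of questions mostly concerns the singular weight (see e.g.\ \cite{Kie21}) and the \emph{critical} weight $(n-1)/2$. In 1977, Serre and Stark \cite{SS77} showed that modular forms of weight $1/2$ are theta series. Skoruppa \cite{Sko85,Sko08} deduced a description of Jacobi forms of critical weight by invariants of Weil representations. In 1992, Weissauer \cite{Wei92} related Siegel modular forms of degree two and weight one to binary theta series. In 2007, Ibukiyama and Skoruppa \cite{IS07} obtained vanishing theorems for these forms from their Fourier--Jacobi coefficients. In 2024, Li and Wang \cite{LW24} found the exact levels at which Jacobi forms of weight one vanish. The isomorphism they start from \cite[Proposition 3.2]{LW24} can be read as saying that a Jacobi form of weight one is a sum of restrictions of singular Jacobi forms in one more variable.

We show that the same principle holds for the orthogonal modular forms themselves, and that it persists in a range of weights where the Fourier--Jacobi coefficients are no longer constrained by the Serre--Stark theorem. Our first main theorem says that the two constructions above give everything.

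\begin{theorem}[Theorem \ref{th:main}]\label{MTH1}
Let $F$ be a cusp form of weight $k\leq \frac{2n}{3}-1$ on a congruence subgroup of $\SO^+(V)$. Then $F$ is the sum of an additive lift and finitely many harmonic pullbacks of singular modular forms on groups $\Orth(2w+2,2)$ with $(n-1)/2\leq w\leq k$.
\end{theorem}

For example, this covers the weights up to $11$ for polarized K3 surfaces ($n=19$), up to $12$ for $n=20$, and up to $16$ for $n=26$. There is no condition on the discriminant or the level. The summands may have larger level than $F$.

In the critical weight the singular forms can be written down, and the proof is elementary. Cl\'ery and Gritsenko \cite{CG13} constructed cusp forms of critical weight by restricting singular forms. Our second main theorem is the converse.

\begin{theorem}[Theorem \ref{th:critical}]\label{MTH2}
Let $n$ be odd. Every cusp form of weight $(n-1)/2$ on a congruence subgroup of $\SO^+(V)$ is a finite sum of restrictions of singular modular forms on $\Orth(n+1,2)$.
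\end{theorem}

Our third main theorem has no upper bound on the weight. All automorphic $L$-functions are normalized to have center $1/2$, and $L^S$ is the Euler product over the primes outside a finite set $S$.

\begin{theorem}[Theorem \ref{th:criterion}]\label{MTH3}
Let $n\geq5$, let $F$ be a cuspidal Hecke eigenform of weight $k$, and let $f$ be an elliptic newform of weight $w$ with $2\leq w\leq \min\{k,n-2\}$. Suppose that $L^S(s,F\times f)$ has a pole at $s=(n-w+1)/2$ for all sufficiently large $S$. Then $F$ is a sum of harmonic pullbacks of singular modular forms of weight $w$ on $\Orth(2w+2,2)$.
\end{theorem}

Theorems \ref{MTH1} and \ref{MTH3} come from two uses of one integral, due to Ginzburg, Piatetski-Shapiro and Rallis \cite{GPSR97}. It pairs $F$ with the restriction of a Klingen Eisenstein series on $\Orth(n+1,2)$. We compute its archimedean factor and find that it has a pole to the right of the center when $k$ is small. This forces the twists of $F$ by all non-self-dual newforms of weight $k$ to vanish at one fixed point. Together with Arthur's classification and a non-vanishing theorem of Friedberg and Hoffstein, this leaves only two shapes for the Arthur parameter of $F$. The first belongs to additive lifts. For the second, an Eisenstein series has a pole, and its residue is a holomorphic form on $\Orth(n+1,2)$ which sees $F$ and has a parameter of the same shape. The residue is not cuspidal, but after a truncation the argument can be repeated. It stops when the weight has become singular.

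As an application, we obtain the following description of the Hecke eigenvalues.

\begin{corollary}\label{cor:L}
Let $F$ be a cuspidal Hecke eigenform of weight $k$ with $n/2\leq k\leq 2n/3-1$ which is not an additive lift. Then there is a self-dual newform $f=\sum a_m\ee(mz)$ of weight $w\leq k$ such that the standard $L$-function of $F$ is
$$
L^S(s,F)=L^S(s,\Pi)\prod_{a=0}^{n-w-1}D^S\Big(s+\frac n2-1-a,f\Big),
$$
where $D(s,f)=\sum a_mm^{-s}$ and $\Pi$ is an automorphic representation of $\GL_r$ with $r\leq 2w+2-n$.
\end{corollary}

Several ideas are borrowed. The passage from Arthur parameters through poles of $L$-functions to theta lifts is that of Bergeron, Millson and M{\oe}glin \cite{BMM17}. They work with cohomological representations, as do Horinaga and Ma \cite{HM26}. The representations here have singular infinitesimal character, and the second shape of parameter is what calls for a new argument. Raising the rank by holomorphic residues goes back to Weissauer \cite{Wei86} in the Siegel case, and the holomorphy of Klingen Eisenstein series of small weight on $\Orth(n,2)$ has been studied by M\"uller and Scheithauer \cite{MS26}. Periods of residues and of truncated Eisenstein series are used in a similar way in \cite{IY15,JZ20}. The cusp forms obtained by pullback are orthogonal counterparts of Ikeda's Miyawaki lifts \cite{Ike06}. We expect the constant $2/3$ to be optimal, but we do not prove this (see Remark \ref{rem:sharp}).

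The paper is arranged as follows. Section \ref{sec:forms} fixes notation and states the form of Arthur's theorem that we need. Theorem \ref{MTH2} is proved in Section \ref{sec:critical}. Section \ref{sec:RS} contains the computation of the Rankin--Selberg integral. In Section \ref{sec:existence} we construct the singular forms and prove Theorem \ref{MTH3}. In Section \ref{sec:vanishing} we determine the Arthur parameters, and Section \ref{sec:classification} completes the proof of Theorem \ref{MTH1}.

\section{Orthogonal modular forms and Arthur parameters}\label{sec:forms}
We write $H=\SO(V)$ and denote by $H^+$ the identity component of $H(\RR)$. For an algebraic group $G$ over $\QQ$ we put $[G]=G(\QQ)\backslash G(\A)$.

Choose isotropic vectors $e,e'\in V$ with $(e,e')=1$. Let $V_1$ be their orthogonal complement, and put $q(y)=-(y,y)$. The map $z\mapsto e'+z-\frac12(z,z)e$ identifies the tube domain $V_1(\RR)+iC$ with $\{Z\in\mathcal A(V):(Z,e)=1\}$, where $C$ is a component of the cone $q>0$. The stabilizer of $\QQ e$ in $H$ is generated by $\SO(V_1)$, the group $N$ of translations $n(x):z\mapsto z+x$, and the elements $m(a)$ which multiply $e$ by $a$ and $e'$ by $a^{-1}$. A modular form has an expansion
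$$
F(z)=\sum_T a(T)\,\ee\big((T,z)\big)
$$
over the vectors of a lattice which lie in the closure of the dual cone $C^*=-C$. It is a cusp form if only vectors in $C^*$ occur, for every choice of $e$. A non-constant form is singular if and only if no vector of $C^*$ occurs.

Fix $Z_0\in\mathcal A(V)$ with $(Z_0,\bar Z_0)=-2$. The stabilizer of $\CC Z_0$ in $H^+$ is $\SO(n)\times\SO(2)$. In the complexified Lie algebra $\bigwedge^2V\otimes\CC$ we have the subspaces $\pp^-=V_+\wedge Z_0$ and $\pp^+=\pp_V^+=V_+\wedge\bar Z_0$, where $V_+=\{Z_0,\bar Z_0\}^\perp$. The functions $h\mapsto F(hZ_0)$, with $F$ holomorphic of degree $-k$, are exactly the functions on $H^+$ which are killed by $\pp^-$, fixed by $\SO(n)$, and of weight $k$ under $\SO(2)$. Such a function generates a quotient of the generalized Verma module $\mathcal N(k)\cong\Sym(\pp^+)$. Let $\Delta\in\Sym^2(\pp^+)$ be a non-zero $\SO(n)$-invariant.

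\begin{lemma}[\cite{Wal79}]\label{lem:Verma}
If $k>n/2-1$, then $\mathcal N(k)$ is irreducible. If $k=n/2-1$, then $\Delta$ is killed by $\pp^-$ and generates the maximal proper submodule of $\mathcal N(k)$.
\end{lemma}

Let $\mathcal L(k)$ be the irreducible representation of $H(\RR)$ induced from the irreducible quotient of $\mathcal N(k)$. All its $\SO(2)$-weights have absolute value at least $k$. Its infinitesimal character is the multiset
\begin{equation}\label{eq:infchar}
\big\{\pm(k-\tfrac n2)\big\}\cup\big\{\pm(\tfrac n2-i):\ 1\leq i\leq [\tfrac n2]\big\}.
\end{equation}

An \emph{adelic form} of weight $k>0$ is a function $\phi$ on $[H]$, invariant under an open subgroup of $H(\A_f)$, such that $\phi(h_\infty h_f)=F_{h_f}(h_\infty Z_0)$ for $h_\infty\in H^+$, with modular forms $F_{h_f}$ of weight $k$. We call these the \emph{components} of $\phi$ and denote their Fourier coefficients by $a_\phi(T,h_f)$. Let $\cM_k(V)$ be the space of adelic forms with $a_\phi(0,h_f)=0$ for all $h_f$, and let $\cS_k(V)$ be the subspace of cusp forms. Every form on a congruence subgroup which vanishes at all zero-dimensional cusps is a component of an element of $\cM_k(V)$.

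Let $J'\subset V$ be an isotropic plane. Its stabilizer $H_{J'}$ has Levi factor $\GL(J')\times\SO(J'^\perp/J')$ and modulus $|\det|^{n-1}$. The constant term of $\phi\in\cM_k(V)$ along $H_{J'}$ is given by the Siegel operator. On $\GL(J')$ it is $|\det|^{k/2}$ times a unitarily normalized holomorphic cusp form of weight $k$. The constant terms along the other proper parabolic subgroups vanish. By Langlands' criterion \cite[I.4.11]{MW95}, $\cM_k(V)$ therefore consists of square-integrable functions when $k\leq n-2$.

\begin{definition}
A \emph{constituent} of weight $k$ is an irreducible $H(\A_f)$-submodule $\pi$ of $\cS_k(V)$, or of $\cM_k(V)$ when $k\leq n-2$. We also write $\pi$ for the discrete automorphic representation $\mathcal L(k)\otimes\pi$ which it generates. A \emph{Hecke eigenform} is a component of an element of a constituent.
\end{definition}

The spaces in this definition are admissible and unitary. Hence they are direct sums of constituents, and every submodule has an orthogonal complement.

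Now let $W=V\oplus K$ with $K$ positive definite. We use the same base point $Z_0$ for $W$, so that $\pp^+_W=\pp^+_V\oplus (K\otimes\CC)$. A harmonic polynomial $P$ of degree $j$ on $K$ is then an element of $\Sym^j(\pp_W^+)$. For $w\leq k$, let $\cP_{k,w}(V)$ be the span of the functions $(P\Phi)|_{H(\A)}$, where $W$ has signature $(2w+2,2)$, $\Phi\in\cM_w(W)$, and $P$ is harmonic of degree $k-w$.

\begin{lemma}\label{lem:pullback}
The space $\cP_{k,w}(V)$ is a submodule of $\cM_k(V)$, and the components of its elements are sums of harmonic pullbacks. If $k>w$, it lies in $\cS_k(V)$. If $\phi\in\cS_k(V)$ is orthogonal to $\cP_{k,w}(V)$, then $\phi$ is orthogonal to $(D\Phi)|_{H(\A)}$ for all $W,\Phi$ as above and all $D\in\Sym^{k-w}(\pp_W^+)$.
\end{lemma}

\begin{proof}
The harmonic polynomials of degree $j=k-w$ are spanned by powers $x^j$ with $x\in K\otimes\CC$, where $x$ is isotropic if $j\geq2$. The one-parameter group of $x\wedge \bar Z_0$ moves $Z_0$ along the line $Z_0+\CC x$ if $x$ is isotropic, and does so to first order in general. For $h\in H^+$, the value $(x^j\Phi)(h)$ is thus a constant multiple of $\partial_t^j\,\Phi(hZ_0+tx)|_{t=0}$. Differentiating the Fourier expansion gives \eqref{eq:pullback} up to a non-zero constant, at every cusp of $V$. If $j>0$, only terms with $x\neq0$ survive in \eqref{eq:pullback}, so the result is a cusp form.

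For the last claim we use the decomposition
$$
\Sym^j(\pp^+_W)=\{\text{harmonic polynomials on }K\}+\pp_V^+\Sym^{j-1}(\pp^+_W)+\Delta\Sym^{j-2}(\pp^+_W).
$$
The module generated by $\Phi$ is unitary, so $\Delta\Phi=0$ by Lemma \ref{lem:Verma}. The middle term pairs to zero with $\phi$ by integration by parts, since $\pp^-\phi=0$.
\end{proof}

For a unitary cuspidal representation $\tau$ of $\GL_r(\A)$ and $d\geq 1$, let $\tau[d]$ denote the isobaric sum of the $\tau|\det|^{(d-1)/2-a}$ with $0\leq a<d$. We call it a \emph{block} of rank $r$ and length $d$.

\begin{theorem}\label{th:Arthur}
Let $U$ be a rational quadratic space of dimension $m\geq3$, and let $\pi$ be an irreducible subrepresentation of $L^2([\SO(U)])$. There is an isobaric representation $\psi(\pi)=\boxplus_i\,\tau_i[d_i]$ of $\GL_{2[m/2]}(\A)$, with all $\tau_i$ self-dual, which has the same infinitesimal character as $\pi$ and the same Satake parameters at almost all primes.
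\end{theorem}

For quasi-split groups this is due to Arthur \cite{Art13}. For the other forms see \cite[Theorem 2.1]{CZ21} and \cite{Ish24}, and see \cite{Shi24} for the infinitesimal character. The results which these works assume are supplied by \cite{AGIKMS} and \cite{HD26}. We use neither local packets nor the multiplicity formula.

\begin{lemma}\label{lem:block}
Suppose that $m\geq7$ and that $\pi$ in Theorem \ref{th:Arthur} is a subquotient of the representation normalized induced from $\tau|\det|^{\pm s}\otimes\sigma$. Here $s>0$, $\tau$ is unitary cuspidal on $\GL_2$, and $\sigma$ is discrete on a special orthogonal group in $m-4$ variables. Then $\tau$ is self-dual, and $\psi(\pi)$ has a block $\tau[d]$ with $d\geq 2s+1$.
\end{lemma}

\begin{proof}
By \cite{JS81} we have $\psi(\pi)=\tau|\det|^{\pm s}\boxplus\tau^\vee|\det|^{\mp s}\boxplus\psi(\sigma)$, and the cuspidal summands of the two sides agree.
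\end{proof}

We will use the following facts on unitary cuspidal representations $\tau_1,\tau_2$ with central characters of finite order \cite{JS81,Sha81}. The completed function $L(s,\tau_1\times\tau_2)$ has no zeros outside the strip $0<\re s<1$. The function $L^S(s,\tau_1\times\tau_2)$ has no zeros in $\re s\geq1$ and no poles in $\re s>1$. It is entire if $\tau_2\not\cong\tau_1^\vee$, and otherwise it has a pole at $s=1$.

\section{Critical weight and Skoruppa's approach}\label{sec:critical}
This section does not use Theorem \ref{th:Arthur}. Choose rational isotropic vectors $\ell,\ell'$ in the closure of $C$ with $(\ell,\ell')=-1$, and let $V_2$ be their orthogonal complement in $V_1$. Let $\mathcal J_\ell\subset H$ be the Jacobi group of the plane $\langle e,\ell\rangle$. It consists of the elements which preserve this plane, have determinant one on it, and act trivially on $\langle e,\ell\rangle^\perp/\langle e,\ell\rangle$.

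\begin{lemma}\label{lem:generate}
Let $W=V\oplus K$ with $K$ positive definite or zero, and let $\Gamma\subset\SO^+(V)$ be arithmetic. The group generated by $\Gamma\cap\mathcal J_\ell$, $\Gamma\cap\mathcal J_{\ell'}$ and the translations by a lattice in $V_2\oplus K$ contains an arithmetic subgroup of $\SO(W)$.
\end{lemma}

\begin{proof}
The rational roots of $\SO(W)$ are $\pm\epsilon_1\pm\epsilon_2$, $\pm\epsilon_1$ and $\pm\epsilon_2$, where $e$ and $\ell$ have weights $\epsilon_1$ and $\epsilon_2$. The two Jacobi groups provide lattices in the four long root groups, and the translations provide a lattice in $U_{\epsilon_1}$. The commutators of $U_{\pm\epsilon_2-\epsilon_1}$ with $U_{\epsilon_1}$ lie in the abelian group $U_{\pm\epsilon_2}U_{\epsilon_1\pm\epsilon_2}$. Taking powers, we obtain lattices in $U_{\pm\epsilon_2}$, and then in the same way in $U_{-\epsilon_1}$. In an absolutely almost simple group of rational rank at least two, arithmetic subgroups of two opposite maximal unipotent subgroups generate a group containing an arithmetic subgroup \cite{Vas73,Rag92}.
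\end{proof}

\begin{theorem}\label{th:critical}
Let $n$ be odd, and let $F=\sum a(T)\ee((T,z))$ be a cusp form of weight $(n-1)/2$ on a congruence subgroup $\Gamma$. For a squarefree integer $t\geq1$, put $W_t=V\oplus\QQ v$ with $(v,v)=t$, and
$$
\Phi_t(z+uv)=\frac12\sum_{T\in C^*}\ \sum_{\substack{c\in\QQ\\ tc^2=q(T)}}a(T)\,\ee\big((T,z)+tcu\big).
$$
Then $\Phi_t$ is a singular modular form on $W_t$. It vanishes for almost all $t$, and $F=\sum_t\Phi_t|_{u=0}$.
\end{theorem}

\begin{proof}
The vectors $T+cv$ in the sum are isotropic and lie in a lattice, and $a(T)$ grows polynomially. Hence $\Phi_t$ converges on the tube domain of $W_t$ and is invariant under a lattice of translations. The identity $F=\sum_t\Phi_t|_{u=0}$ is clear. We extend $\Phi_t$ to $\mathcal A(W_t)$ with degree $-(n-1)/2$, and we show that it is invariant under $\Gamma\cap\mathcal J_\ell$.

Write $z=z_1\ell+z_2\ell'+\mathfrak z$ with $\mathfrak z\in V_2\otimes\CC$, and fix a rational number $m>0$. Let $\Theta_t$ be the space of theta functions
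$$
\ee(mz_1)\sum_{x\in V_2,\ c\in\QQ}\beta(x,c)\,\ee\Big(\frac{(x,x)+tc^2}{2m}\,z_2+(x,\mathfrak z)+tcu\Big),
$$
where $\beta$ is supported on a lattice, periodic under a sublattice, and even in $c$. These are theta functions in $n-1$ variables, so $\Theta_t$ is stable under $\mathcal J_\ell(\QQ)$ in weight $(n-1)/2$. Restriction to $u=0$ defines a $\mathcal J_\ell(\QQ)$-equivariant map on $\bigoplus_t\Theta_t$. This map is injective. Indeed, the image determines $\beta(x,c)$ for each $t$ and each $c\neq0$, and hence for $c=0$ by periodicity.

Let $F_m$ be the part of the Fourier series of $F$ with $(T,\ell)=m$. The coefficients in its theta decomposition are cusp forms of weight $(n-1)/2-(n-2)/2=1/2$ on a congruence subgroup. By \cite[Theorems A and B]{SS77}, they are linear combinations of unary theta series without constant term. So $F_m$ is the restriction of an element $(\theta_{m,t})_t$ of $\bigoplus_t\Theta_t$ for which all $\beta(x,0)$ vanish. By injectivity, each $\theta_{m,t}$ is invariant under $\Gamma\cap\mathcal J_\ell$. Comparing coefficients gives $\Phi_t=\sum_m\theta_{m,t}$, which proves the invariance.

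The definition of $\Phi_t$ does not involve $\ell$, so it is also invariant under $\Gamma\cap\mathcal J_{\ell'}$. By Lemma \ref{lem:generate} it is a modular form, and its weight is $(n+1)/2-1$. By the same lemma with $K=0$, all the forms $\Phi_t|_{u=0}$ lie in one finite-dimensional space. Their Fourier expansions have disjoint supports, so almost all of them vanish.
\end{proof}

\section{Restriction of Klingen Eisenstein series}\label{sec:RS}
From now on $n\geq5$. In this section $\pi$ is a constituent of weight $k>n/2-1$, and $\tau$ is the unitary cuspidal representation of $\GL_2(\A)$ attached to a newform of weight $w$ with $2\leq w\leq k$, of any level and character. We put
$$
j=k-w,\qquad s_0=\frac{n-w}{2},\qquad s_1=\frac{n-k}{2}-1.
$$

Since the weight is not singular, there are $\phi\in\pi$ and $T\in C^*$ with $a_\phi(T,1)\neq0$. The complement $V_0$ of $T$ in $V_1$ is positive definite of dimension $n-1$. Put $H_0=\SO(V_0)$. The function $t\mapsto a_\phi(T,t_f)$ is a non-zero automorphic form on the compact quotient $[H_0]$. So there are an irreducible automorphic representation $\sigma$ of $H_0$, trivial at infinity, and a vector $\nu\in\sigma$ such that
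\begin{equation}\label{eq:Bessel}
\beta(\nu,\phi):=\int_{[H_0]}\nu(t)\,\overline{a_\phi(T,t_f)}\,dt\neq0.
\end{equation}
These data do not depend on $\tau$. We set
$$
W=V\oplus\QQ v,\quad (v,v)=q(T),\qquad G=\SO(W),\qquad J=\langle e,T+v\rangle .
$$
The plane $J$ is isotropic. Its stabilizer $G_J$ has Levi factor $\GL(J)\times H_0$ and modulus $|\det|^n$. Let $\hgt$ be the extension of $|\det|$ from $G_J(\A)$ to $G(\A)$ by the Iwasawa decomposition.

Let $I(s)$ be the representation of $G(\A)$ normalized induced from $\tau|\det|^s\otimes\sigma$, realized in functions on $G_J(\QQ)\backslash G(\A)$. By a \emph{section} $\xi_s$ we mean a finite linear combination, with entire coefficients, of flat sections which are finite under the maximal compact subgroup. The Eisenstein series
$$
E(g,s)=\sum_{\gamma\in G_J(\QQ)\backslash G(\QQ)}\xi_s(\gamma g)
$$
has constant term $E_J=\xi_s+M(s)\xi_s$ along $G_J$. Its constant terms along the other standard proper parabolic subgroups vanish. Its poles in $\re s>0$ are real and simple, with square-integrable residues \cite[IV.1, IV.3]{MW95}.

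\begin{lemma}\label{lem:orbits}
The group $H(\QQ)$ has two orbits on the isotropic planes of $W$, namely the orbit of $J$ and the set of planes contained in $V$. The stabilizer of $J$ is $H_J=(m(\GL_1)\times H_0)\ltimes N$.
\end{lemma}

\begin{proof}
A plane not contained in $V$ has the form $\langle e_1,T_1+v\rangle$ with $e_1,T_1\in V$, $(e_1,e_1)=(e_1,T_1)=0$ and $(T_1,T_1)=(T,T)$. The first claim follows from Witt's theorem. An element of $H$ preserves $J$ if and only if it preserves $\QQ e$ and fixes $T$ modulo $e$.
\end{proof}

The element $n(x)$ acts on $J$ by $T+v\mapsto T+v-(T,x)e$, so $H_J$ maps onto the mirabolic subgroup of $\GL(J)$. Extend $\ee$ to a character of $\A/\QQ$ and put
$$
\cW_s(g)=\int_{[N]}\xi_s(n(x)g)\,\ee(-(T,x))\,dx,\qquad \phi_T(h)=\int_{[N]}\phi(n(x)h)\,\ee(-(T,x))\,dx.
$$
The Whittaker expansion of $\tau$ reads $\xi_s(g)=\sum_{\alpha\in\QQ^\times}\cW_s(m(\alpha)g)$.

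\begin{lemma}\label{lem:convergence}
For $\re s$ large, the following two integrals converge absolutely and are equal:
$$
\cZ(s):=\int_{H_J(\QQ)\backslash H(\A)}\xi_s(h)\overline{\phi(h)}\,dh=\int_{H_0(\QQ)N(\A)\backslash H(\A)}\cW_s(h)\overline{\phi_T(h)}\,dh .
$$
For $X>0$, the part of the first integral where $\hgt(h)>X$ converges absolutely and locally uniformly for all $s$. The same holds for the flat sections of which $M(s)\xi_s$ is a combination.
\end{lemma}

\begin{proof}
Write $h=n(x)m(a)g\kappa$ with $g\in\SO(V_1)(\A)$ and $\kappa$ in a compact set. Let $r$ be the adelic norm of the vector $g^{-1}T+v$. It is bounded below, because the $v$-coordinate of this vector is $1$. In the Iwasawa decomposition of $n(x)m(a)g$ in $G$, the component in $\GL(J)$ is triangular with diagonal entries $a$ and $b$, where $|b|\asymp r^{-1}$. Hence $\hgt(h)\asymp|a|/r$, and the rapid decay of Whittaker functions gives
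$$
\sum_{\alpha\in\QQ^\times}|\cW_s(m(\alpha)h)|\ll_B (|a|/r)^{\re s+n/2}\,(|a|r)^{-B}\qquad\text{for every }B\geq1 .
$$
Since $[H_0]$ is compact, the coset $H_0(\QQ)g$ contains an element whose norm is bounded by a constant times a fixed power of $r$. Therefore, for some $c$, we have $|\phi(h)|\ll(|a|+|a|^{-1})^cr^c$, and the subset $r\leq t$ of $H_0(\QQ)\backslash\SO(V_1)(\A)$ has volume $O(t^c)$. Take $\re s$ large. Using $B=1$ for $|a|\leq1$ and a large $B$ for $|a|>1$, we see that $|\phi(h)|\sum_\alpha|\cW_s(m(\alpha)h)|$ is integrable. We may then unfold the sum over $\alpha$ and integrate over $[N]$, which gives the equality. On the set $\hgt>X$, a flat section at any $s$ is dominated by a multiple of the same section at a large real point. This proves the remaining claims.
\end{proof}

We now choose the section at infinity. For $h_\infty\in H^+$ with image $z=x+iy$ in the tube domain, we have $\phi_T(h_\infty h_f)=a_\phi(T,h_f)B_T(h_\infty)$ with
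$$
B_T(h_\infty)=(h_\infty Z_0,e)^{-k}\,\ee\big((T,z)\big),\qquad |(h_\infty Z_0,e)|^{-2}=q(y).
$$
For $h_\infty\notin H^+$ the function $\phi_T$ vanishes, because $m(-1)\notin H^+$ and $a_\phi(-T,\cdot)=0$. For $g\in G^+$ put
$$
\omega_1=(gZ_0,T+v),\qquad\omega_2=(gZ_0,e),\qquad b(g)=\omega_2\,(gv,T+v)-\omega_1\,(gv,e).
$$
Then $\im(\omega_1\bar\omega_2)>0$. For any integer $i\geq0$ we define
\begin{equation}\label{eq:section}
\cW^{(i)}_{s}(g)=\omega_2^{-w}\,\ee(\omega_1/\omega_2)\;\overline{b(g)}^{\,i}\;\im(\omega_1\bar\omega_2)^{-s-i-(n-w)/2}
\end{equation}
on $G^+$, and we extend this function by zero to $G(\RR)$.

\begin{lemma}\label{lem:arch}
The function $\cW_s^{(i)}$ is the Whittaker function of a section of $I_\infty(s)$. Moreover, there are constants $c\neq0$ and $A>0$ such that
\begin{equation}\label{eq:gamma}
\cZ_\infty(s):=\int_{N(\RR)\backslash H^+}\cW^{(j)}_{s}\,\overline{B_T}\,dh=c\,A^s\,\frac{\Gamma\big(s+j+\frac{3w-n}{2}\big)\,\Gamma\big(s+j+1-\frac{n-w}{2}\big)}{\Gamma\big(s+j+\frac{w+1}{2}\big)} .
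\end{equation}
\end{lemma}

\begin{proof}
The function \eqref{eq:section} is left invariant under all elements of $G^+$ which fix $J$ pointwise, and it is finite under the maximal compact subgroup. Let $p\in\GL(J)(\RR)$ have positive determinant. Replacing $g$ by $pg$ divides both $b(g)$ and $\im(\omega_1\bar\omega_2)$ by $\det p$. As a function of $p$, the factor $\omega_2^{-w}\ee(\omega_1/\omega_2)$ is $(\det p)^{w/2}$ times a multiple of a translate of the lowest weight Whittaker function of $\tau_\infty$. The total power of $\det p$ is $s+n/2$, which proves the first claim.

On $H^+$ we have $b=q(T)\omega_2$ and $\im(\omega_1\bar\omega_2)=(T,y)/q(y)$. The invariant measure on the tube domain is $q(y)^{-n}dx\,dy$. With $u=s+j+(n-w)/2$, the integral is thus a non-zero multiple of
$$
\int_C q(y)^{w-n+u}\,(T,y)^{-u}\,e^{-4\pi(T,y)}\,dy .
$$
Put $y=t(y_0+x)$, where $y_0=-T/\sqrt{q(T)}$, $t>0$, and $x$ lies in the unit ball of $V_0(\RR)$. The integral becomes
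$$
q(T)^{-u/2}\int_0^\infty t^{u+2w-n-1}e^{-4\pi\sqrt{q(T)}\,t}\,dt\int_{|x|<1}(1-|x|^2)^{u+w-n}\,dx .
$$
The last factor is $\pi^{(n-1)/2}\,\Gamma(u+w-n+1)/\Gamma(u+w-\frac{n-1}{2})$, and \eqref{eq:gamma} follows.
\end{proof}

At the good primes we quote the unramified computation of Ginzburg, Piatetski-Shapiro and Rallis \cite{GPSR97}; see also \cite{JZ14,Sou17}. Let $p$ be an odd prime such that $\pi_p,\sigma_p,\tau_p$ are unramified, $q(T)$ is a unit, and $e,e',T$ lie in the unimodular lattice defining the maximal compact subgroup. Let $\phi^0\in\pi_p$ and $\nu^0\in\sigma_p$ be spherical vectors, and let $\cW^0_s$ be the $\sigma_p$-valued Whittaker function of the spherical section with $\cW_s^0(1)=\nu^0$. Then, for a Bessel pairing $\beta_p$, that is, a pairing with the same equivariance under $(H_0N)(\QQ_p)$ as \eqref{eq:Bessel},
\begin{equation}\label{eq:unramified}
\int_{(H_0N)(\QQ_p)\backslash H(\QQ_p)}\beta_p\big(\cW^0_s(h),\pi_p(h)\phi^0\big)\,dh=\frac{L(s+\frac12,\pi_p\times\tau_p)\,\beta_p(\nu^0,\phi^0)}{L(s+1,\sigma_p\times\tau_p)\,L(2s+1,\tau_p,\varrho)} .
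\end{equation}
Here $\varrho=\bigwedge^2$ if $\dim W$ is even, and $\varrho=\Sym^2$ otherwise.

\begin{proposition}\label{prop:Euler}
There is a finite set of primes $S_0$, independent of $\tau$, with the following property. For every finite $S\supset S_0$ outside of which $\tau$ is unramified, there is a section $\xi_s$ of $\SO(2)$-weight $k$ such that
\begin{equation}\label{eq:Euler}
\cZ(s)=\cZ_\infty(s)\,\frac{L^S(s+\frac12,\pi\times\tau)}{L^S(s+1,\sigma\times\tau)\,L^S(2s+1,\tau,\varrho)} .
\end{equation}
\end{proposition}

\begin{proof}
Choose $S_0$ so that outside of it $\phi$ and $\nu$ are spherical, the conditions above on $p$, $T$ and the lattice hold, and the Satake parameters of $\pi$ and $\sigma$ are those of $\psi(\pi)$ and $\psi(\sigma)$. Take $\cW_s^{(j)}$ at infinity and the spherical section outside $S$. By Lemma \ref{lem:convergence}, and by \eqref{eq:unramified} applied to one prime after another, $\cZ(s)$ is the right-hand side of \eqref{eq:Euler} multiplied by
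\begin{equation}\label{eq:ramified}
\int_{(H_0N)(\QQ_S)\backslash H(\QQ_S)}\beta\big(\cW_{S,s}(h),\pi(h)\phi\big)\,dh .
\end{equation}
For $p\in S$, the set $G_J(\QQ_p)H(\QQ_p)$ is open in $G(\QQ_p)$, and the Kirillov model of $\tau_p$ contains $C_c^\infty(\QQ_p^\times)$. So every smooth function on $H(\QQ_S)$ with the required equivariance, and with compact support modulo $(H_0N)(\QQ_S)$, is the restriction of $\cW_{S,s}$ for a suitable section. Take the function supported on $(H_0N)(\QQ_S)U$ with value $\nu$ on $U$, where $U$ is a small compact open subgroup. Then \eqref{eq:ramified} is a non-zero constant by \eqref{eq:Bessel}, and we rescale the section.
\end{proof}

By Deligne's bound, $L^S(2s+1,\tau,\varrho)$ is holomorphic and non-zero for $\re s>0$. It remains to relate $\cZ(s)$ to the Eisenstein series.

\begin{lemma}\label{lem:period}
\begin{enumerate}
\item If $\phi$ is a cusp form, then $\int_{[H]}E(h,s)\overline{\phi(h)}\,dh=\cZ(s)$.
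\item Suppose that $w\leq n-2$, and that either $\phi$ is a cusp form or $k=w$. Then $\cZ(s)$ has at most a simple pole at $s_0$. With $\cE=\Res_{s=s_0}E(\cdot,s)$, we have
$$
\int_{[H]}\cE(h)\overline{\phi(h)}\,dh=\Res_{s=s_0}\cZ(s).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J'\subset V$ be an isotropic plane, and choose $\gamma_0\in G(\QQ)$ with $\gamma_0J'=J$. The function $\xi_s(\gamma_0h)$ is left invariant under the adelic unipotent radical of $H_{J'}$. So when we unfold by Lemma \ref{lem:orbits}, the orbit of $J'$ only involves the constant term of $\phi$ along $H_{J'}$. This proves (1), and (2) for cusp forms.

Now let $k=w\leq n-2$, so that $s_0=s_1+1$ and $s_1\geq0$. For large $X$, let $1_{>X}$ and $1_{\leq X}$ be the characteristic functions of $\hgt>X$ and $\hgt\leq X$. Arthur's truncation of $E$ is
$$
\Lambda^XE(g,s)=E(g,s)-\sum_{\gamma\in G_J(\QQ)\backslash G(\QQ)}(E_J\cdot 1_{>X})(\gamma g).
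$$
It is bounded on $[G]$, locally uniformly in $s$ away from the poles \cite[I.2.13]{MW95}, and $\phi$ is integrable on $[H]$. For $\re s$ large, $\Lambda^XE$ is the sum over $\gamma$ of $\xi_s1_{\leq X}-M(s)\xi_s\,1_{>X}$.

We first check absolute convergence on the orbit of $J'$. Let $y\gg1$ be the height of the $\GL(J')$-component of $h$ in a Siegel set. The sections decrease rapidly in $y$. On $\hgt(\gamma_0h)\leq X$ the moderate growth of $\phi$ suffices, as $\re s$ is large. On $\hgt(\gamma_0h)>X$, reduction modulo $H_{J'}(\QQ)$ brings the imaginary part of the point of the tube domain into a fixed set $y_1+C$ with $y_1\in C$. The components of $\phi$ are bounded there, so $|\phi(h)|\ll(y\hgt(\gamma_0h))^{k/2}$. The modulus of $H_{J'}$ is $|\det|^{n-1}$, and $\pm s+n/2+k/2-(n-1)=\pm s-s_1$. Hence the term with $M(s)\xi_s1_{>X}$ converges absolutely for $\re s>-s_1$.

The constant term of $\phi$ is homogeneous of degree $k/2$ in $|\det|$. Unfolding therefore gives
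\begin{equation}\label{eq:truncated}
\int_{[H]}\Lambda^XE\cdot\bar\phi=\cZ(s)-\int_{H_J(\QQ)\backslash H(\A)}E_J1_{>X}\,\bar\phi+c_1(s)\frac{X^{s-s_1}}{s-s_1}-c_2(s)\frac{X^{-s-s_1}}{s+s_1},
\end{equation}
where the last two terms are the contributions of $\xi_s$ and $M(s)\xi_s$ on the orbit of $J'$. The function $c_1$ is entire, and $c_2$ has at most the poles of $M(s)\xi_s$. By Lemma \ref{lem:convergence}, the same is true of the integral on the right. So \eqref{eq:truncated} continues to a neighborhood of $s_0$ and shows that $\cZ(s)$ has at most a simple pole there.

Take residues at $s_0$. The term with $c_1$ disappears. The residues of the two subtracted terms add up to the unfolding of $\int_{[H]}(\cE-\Lambda^X\cE)\bar\phi$, which we have seen to be absolutely convergent. This proves (2).
\end{proof}

\section{Existence of singular extensions}\label{sec:existence}
Let $\tau$ come from a newform of weight $w$ with $2\leq w\leq n-2$. We say that a constituent $\pi$ on $V$ is of \emph{type $\tau$} if $L^S(s,\pi\times\tau)$ has a pole at $s=(n-w+1)/2$ for all sufficiently large $S$. This depends only on the isomorphism class of $\pi$, and by Theorem \ref{th:Arthur} it forces $\tau$ to be self-dual. The next proposition moves this property from $n$ to $n+1$.

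\begin{proposition}\label{prop:ascent}
Let $\pi$ be a constituent of type $\tau$ and weight $k$, with $k\geq w$ and $k>n/2-1$. Suppose that $\pi$ is cuspidal or that $k=w$. Then $w\geq(n-1)/2$. Moreover, there are a space $W\supset V$ of signature $(n+1,2)$, a constituent $\Pi\subset\cM_w(W)$ of type $\tau$, a form $\Psi\in\Pi$ and an element $D\in\Sym^{k-w}(\pp^+_W)$ such that $(D\Psi)|_{H(\A)}$ is not orthogonal to $\pi$.
\end{proposition}

\begin{proof}
We examine \eqref{eq:Euler} at $s=s_0$, for $S$ large. By \eqref{eq:gamma}, $\cZ_\infty(s_0)$ is a non-zero multiple of $\Gamma(k)\Gamma(j+1)/\Gamma(j+\frac{n+1}{2})$. The numerator has a pole by assumption.

The function $L^S(s,\sigma\times\tau)$ has no pole at $s_0+1$. Otherwise $\psi(\sigma)$ would have a block $\tau[d]$ with $d\geq2s_0+1$, and its infinitesimal character would contain
$$
\frac{w-1}{2}+\frac{d-1}{2}\geq\frac{n-1}{2}.
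$$
But $\sigma_\infty$ is the trivial representation of $\SO(n-1)$, for which the largest entry is $(n-3)/2$. It follows that $\cZ(s)$ has a pole at $s_0$. By Lemma \ref{lem:period} this pole is simple, so
\begin{equation}\label{eq:nonzero}
L^S(s_0+1,\sigma\times\tau)\neq0\qquad\text{for all sufficiently large }S,
\end{equation}
and $\int_{[H]}\cE\bar\phi\neq0$.

The residue $\cE$ generates a direct sum of irreducible discrete representations, each of which is a quotient of $I(s_0)$. Let $\Pi$ be one of them. By Lemma \ref{lem:block}, $\psi(\Pi)$ has a block of rank two and length at least $n-w+1$. Hence $2(n-w+1)\leq n+3$, that is, $w\geq(n-1)/2$. Furthermore,
$$
L^S(s,\Pi\times\tau)=L^S(s-s_0,\tau\times\tau)\,L^S(s+s_0,\tau\times\tau)\,L^S(s,\sigma\times\tau).
$$
By \eqref{eq:nonzero}, this has a pole at $s_0+1=((n+1)-w+1)/2$ for all large $S$.

We claim that $\Pi_\infty$ is the representation $\mathcal L(w)$ of $G(\RR)$. Since $H_0(\RR)$ is compact and $s_0>0$, the representation $I_\infty(s_0)$ is a standard module. So $\Pi_\infty$ is its Langlands quotient, which is the unique irreducible submodule of $I_\infty(-s_0)$. By Lemma \ref{lem:arch}, $I_\infty(-s_0)$ contains the vector
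$$
\cW=\cW^{(0)}_{-s_0}=\omega_2^{-w}\,\ee(\omega_1/\omega_2).
$$
This is a holomorphic function of $gZ_0$ of degree $-w$, so it generates a quotient of $\mathcal N(w)$. If $w>(n-1)/2$, the claim follows from Lemma \ref{lem:Verma}, applied to $W$.

If $w=(n-1)/2$, we must also show that $\Delta\cW=0$. By Lemma \ref{lem:Verma}, $\Delta\cW$ is a holomorphic function of degree $-w-2$. It transforms like $\cW$ under all real translations of the tube domain of $W$, so it is a multiple of $\omega_2^{-w-2}\ee(\omega_1/\omega_2)$. A scalar $t>0$ in $\GL(J)$ multiplies the latter function by $t^{w+2}$, but it multiplies $\Delta\cW$ by $t^w$. So the multiple is zero, and the claim is proved.

The constant terms of $\Pi$ along the stabilizer of an isotropic line vanish. Hence its vectors of weight $w$ form a constituent of type $\tau$ in $\cM_w(W)$. Finally, $\cE$ has $\SO(2)$-weight $k$, so it is a finite sum of vectors $D\Psi$ as in the statement. One of them pairs non-trivially with $\phi$.
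\end{proof}

\begin{theorem}\label{th:criterion}
Let $\pi$ be a constituent of type $\tau$ and weight $k\geq w$, and suppose that $\pi$ is cuspidal or that $k=w$. Then $\pi\subset\cP_{k,w}(V)$.
\end{theorem}

\begin{proof}
We work in $\cM_w(V)$ if $k=w$, and in $\cS_k(V)$ if $k>w$. By Lemma \ref{lem:pullback}, this space is the direct sum of $\cP_{k,w}(V)$ and its orthogonal complement. The projection of $\pi$ to the complement is either zero or a constituent of type $\tau$. So it is enough to show that no constituent of type $\tau$ in this space is orthogonal to $\cP_{k,w}(V)$.

Let first $k=w$. We use induction on $2w+2-n\geq0$. If this number is zero, then $\cP_{w,w}(V)=\cM_w(V)$. Otherwise Proposition \ref{prop:ascent} gives $W$ and $\Psi$ such that $\Psi|_{H(\A)}$ is not orthogonal to $\pi$. By induction $\Psi\in\cP_{w,w}(W)$, and therefore $\Psi|_{H(\A)}\in\cP_{w,w}(V)$.

Now let $k>w$, and take $W$, $\Psi$ and $D$ from Proposition \ref{prop:ascent}. By the first case, $\Psi$ is a sum of restrictions of singular forms $\Phi_i\in\cM_w(W_i)$ with $W_i\supset W$. Since $\pp^+_W\subset\pp^+_{W_i}$, some $(D\Phi_i)|_{H(\A)}$ is not orthogonal to $\pi$. By Lemma \ref{lem:pullback}, $\pi$ is not orthogonal to $\cP_{k,w}(V)$.
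\end{proof}

\section{Vanishing of twisted $L$-values}\label{sec:vanishing}
In this section $n/2\leq k\leq 2n/3-1$, so that $n\geq6$ and $3\leq k\leq n-3$. We put
$$
\lambda=k-\frac n2,\qquad \delta=n-k-1 .
$$
Then $\lambda+\delta=n/2-1$, and the conditions on $k$ become $\lambda\geq0$ and $\delta\geq2\lambda+2$. Let $\pi\subset\cM_k(V)$ be a constituent. We call a block of $\psi(\pi)$ \emph{long} if its length is at least $\delta$.

\begin{lemma}\label{lem:long}
There is at most one long block. If it exists, it is of one of the following kinds:
\begin{enumerate}
\item $\chi[d]$, where $\chi$ is a character with $\chi^2=1$ and $d\leq n-1$;
\item $\tau[d]$, where $\tau$ comes from a newform of weight $w\geq2$ and $d\leq n-w$.
\end{enumerate}
\end{lemma}

\begin{proof}
A block of rank $r$ and length $d$ contributes to \eqref{eq:infchar} $r$ strings of $d$ numbers in steps of one. The multiset \eqref{eq:infchar} lies in $[-\lambda-\delta,\lambda+\delta]\cap(\lambda+\ZZ)$ and contains each of $\pm(\lambda+1)$ exactly once. A string which avoids these two numbers has length at most $\max\{\delta-1,2\lambda+1\}<\delta$. So the long blocks contribute at most two strings in total.

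The string of a block of rank one is symmetric about zero. If the block is long, its string contains both numbers, and there is no other long block. The two strings of a long block of rank two have centers $\pm c$ with $c\in\frac12\ZZ$, and $c\neq0$ because $\lambda+1$ occurs only once. A generic unitary representation of $\GL_2(\RR)$ with this infinitesimal character is the discrete series of weight $w=2|c|+1$. The bounds on $d$ hold because no entry of \eqref{eq:infchar} exceeds $n/2-1$.
\end{proof}

\begin{lemma}\label{lem:zero}
Suppose that $\pi$ is cuspidal. Let $\tau'$ come from a newform of weight $k$, and assume that $\tau'$ is not self-dual. If $S\supset S_0$ and $\tau'$ is unramified outside $S$, then
$$
L^S(\delta/2,\pi\times\tau')=0 .
$$
\end{lemma}

\begin{proof}
We apply Section \ref{sec:RS} to $\tau'$, with $w=k$ and $j=0$, at the point $s_1=(\delta-1)/2>0$. The Eisenstein series has no pole there, since a residue would contradict Lemma \ref{lem:block}. By Lemma \ref{lem:period}(1), $\cZ(s)$ is holomorphic at $s_1$. On the other hand, \eqref{eq:gamma} reads
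$$
\cZ_\infty(s)=c\,A^s\,\frac{\Gamma(s-s_1+k-1)\,\Gamma(s-s_1)}{\Gamma\big(s-s_1+\frac{n-1}{2}\big)},
$$
which has a pole at $s_1$. The denominator of \eqref{eq:Euler} is holomorphic at $s_1$, because all blocks of $\psi(\sigma)$ are self-dual. So the numerator vanishes.
\end{proof}

The zero in Lemma \ref{lem:zero} could a priori come from a central value. To exclude this we use \cite[Theorem A]{FH95}, which states the following. If a unitary cuspidal representation of $\GL_2$ over a number field is not self-dual, then it has quadratic twists, with prescribed components at finitely many places, whose central $L$-value is non-zero.

\begin{lemma}\label{lem:twist}
Let $\tau[d]$ be a long block of rank one or two, and let $u_0\in\frac12\ZZ$. One can choose $\tau'$ and $S$ as in Lemma \ref{lem:zero} so that every zero of $L^S(s,\tau\times\tau')$ in $u_0+\ZZ$ is a pole of $L(s,\tau_\infty\times\tau'_\infty)$.
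\end{lemma}

\begin{proof}
We have to arrange that on $u_0+\ZZ$ the completed $L$-function has no zero and the factors at the primes of $S$ have no pole. Choose an imaginary quadratic field $E$ such that the base change $\tau_E$ is cuspidal, and a unitary Hecke character $\mu$ of $E$ of infinity type $(z/|z|)^{k-1}$. Enlarge $S_0$ to contain the primes at which $E$, $\mu$ or $\tau$ ramifies. Multiply $\mu$ by $\eta\circ N_{E/\QQ}$, where $\eta$ is a Dirichlet character which is highly ramified at each prime of $S_0$ and unramified elsewhere. The automorphic induction $\tau_0'$ of $\mu$ comes from a newform of weight $k$. For $p\in S_0$ we have $L(s,\tau_p\times\tau'_{0,p})=1$, and the central character of $\tau'_{0,p}$ has order greater than two.

If $u_0\in\ZZ$, we take $\tau'=\tau_0'$ and $S=S_0$, since no integer lies in the open critical strip.

Let $u_0\notin\ZZ$. If $\tau$ has rank one, we apply \cite[Theorem A]{FH95} to $\tau\otimes\tau'_0$ over $\QQ$ and replace $\tau_0'$ by a quadratic twist. If $\tau$ has rank two, we apply it to $\tau_E\otimes\mu$ over $E$ and replace $\mu$ by a quadratic twist. Neither representation is self-dual, as their central characters show. We obtain $\tau'$ with the same components as $\tau'_0$ at $S_0$ and with $L(\frac12,\tau\times\tau')\neq0$. Let $S$ consist of $S_0$ and the new ramified primes. At a new prime, $\tau_p$ is unramified and tempered, and the parameter of $\tau'_p$ is a bounded representation of the Weil group. So the poles of the local factor lie on the line $\re s=0$.
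\end{proof}

\begin{proposition}\label{prop:parameter}
The parameter $\psi(\pi)$ has exactly one long block, and one of the following holds:
\begin{enumerate}
\item the long block is $\chi[n-1]$, and $\pi$ is cuspidal;
\item the long block is $\tau[n-w]$, where $\tau$ comes from a newform of weight $w$ with $2\leq w\leq k$. In this case $\pi$ is of type $\tau$, and $w=k$ if $\pi$ is not cuspidal.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $\pi$ is not cuspidal. Its constant term embeds it in a representation induced from $\tau|\det|^{-\delta/2}\otimes\sigma'$, where $\tau$ comes from a newform of weight $k$. By Lemma \ref{lem:block}, $\psi(\pi)$ has a block $\tau[d]$ with $d\geq n-k$. Lemma \ref{lem:long} gives $d=n-k$.

Suppose that $\pi$ is cuspidal, and write $\psi(\pi)=\boxplus_i\,\tau_i[d_i]$. For all $\tau'$ and $S$ as in Lemma \ref{lem:zero},
$$
\prod_i\prod_{a=0}^{d_i-1}L^S\Big(\frac{\delta+1-d_i}{2}+a,\ \tau_i\times\tau'\Big)=0 .
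$$
If $d_i<\delta$, all the arguments for this $i$ are at least $1$, and the factors are non-zero. So there is a long block $\tau[d]$, and one of its factors vanishes. Choose $\tau'$ and $S$ by Lemma \ref{lem:twist} with $u_0=(n-k-d)/2$. We find that $L(s,\tau_\infty\times\tau'_\infty)$ has a pole at a point $u\geq u_0$.

If $\tau$ has rank one, this factor is $\Gamma_\CC(s+\frac{k-1}{2})$. Hence $n-k-d\leq1-k$, and Lemma \ref{lem:long} gives $d=n-1$. If $\tau$ has rank two and weight $w$, the factor is
$$
\Gamma_\CC\Big(s+\frac{|k-w|}{2}\Big)\,\Gamma_\CC\Big(s+\frac{k+w}{2}-1\Big).
$$
Together with Lemma \ref{lem:long}, this gives $n-k+|k-w|\leq d\leq n-w$. Hence $w\leq k$ and $d=n-w$.

It remains to check the type in case (2). The long block is longer than all the others. So at $s=(d+1)/2$ every Rankin--Selberg factor of $L^S(s,\pi\times\tau)$ is evaluated at a point $\geq1$. None of these factors vanishes, and one of them is $L^S(\cdot,\tau\times\tau)$ at its pole.
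\end{proof}

\section{Classification in small weight}\label{sec:classification}
We keep the assumption $n/2\leq k\leq2n/3-1$ and turn to the first case of Proposition \ref{prop:parameter}. We need the following theorem of M{\oe}glin and Ginzburg--Jiang--Soudry \cite{Moe97,GJS09}; see also \cite[Section 2]{BMM17}. Let $\tilde\pi$ be an irreducible cuspidal representation of $\Orth(V)(\A)$, and let $\chi^2=1$. If $L^S(s,\tilde\pi\times\chi)$ is holomorphic for $\re s>n/2$ and has a pole at $s=n/2$, then some twist of $\tilde\pi$ by an automorphic quadratic character of $\Orth(V)(\A)$ has a non-zero theta lift to $\Mp_2(\A)$.

\begin{proposition}\label{prop:additive}
If the long block of $\psi(\pi)$ is $\chi[n-1]$, then all components of elements of $\pi$ are additive lifts.
\end{proposition}

\begin{proof}
We may define $\cM_k(V)$ with $\Orth(V)$ in place of $\SO(V)$, as a module over $\Orth(n)\times\Orth(V)(\A_f)$. Restriction to $H(\A)$ is onto and preserves the parameters, so it suffices to prove the statement for $\Orth(V)$.

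Let $\mathcal B$ be the space of adelic forms all of whose components are additive lifts. It is stable under multiplication by automorphic characters. By \cite[Theorem 14.3]{Bor98}, lifts of cusp forms have no constant terms, so $\mathcal B$ is a submodule of $\cM_k(V)$. As in the proof of Theorem \ref{th:criterion}, it is enough to show that a constituent $\tilde\pi$ with long block $\chi[n-1]$ is not orthogonal to $\mathcal B$.

By Proposition \ref{prop:parameter}, $\tilde\pi$ is cuspidal, and the rightmost pole of $L^S(s,\tilde\pi\times\chi)$ is at $s=n/2$. After twisting $\tilde\pi$, we may thus assume that
$$
\theta(\varphi,\phi)(g)=\int_{[\Orth(V)]}\theta(g,h;\varphi)\,\overline{\phi(h)}\,dh
$$
is non-zero for some Schwartz function $\varphi$ and some vector $\phi$ in the automorphic representation generated by $\tilde\pi$. This lift is cuspidal, because $\tilde\pi$ is cuspidal and orthogonal to the constants.

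Consider the Fock model at infinity. Let $x_1,\dots,x_n$ be the positive variables, and let $\zeta,\bar\zeta$ be isotropic linear forms in the two negative variables. A type of $\Orth(n)\times\Orth(2)$ of $\SO(2)$-weight $\pm l$ occurs only in degrees at least $l$. So the lowest type of $\tilde\pi_\infty$ is its type of minimal degree, and it is realized by $\zeta^k$ and $\bar\zeta^k$. By Howe's theory of joint harmonics \cite[Section 4]{How89}, we may take $\varphi_\infty=\zeta^k$ and $\phi$ holomorphic of weight $k$, after exchanging $\zeta$ and $\bar\zeta$ if necessary.

The vector $\zeta^k$ has weight $n/2-1-k$ for $\Mp_2(\RR)$. The raising operator sends it to a multiple of
$$
\sum_ix_i^2\,\zeta^k=\sum_iX_i\big(x_i\zeta^{k-1}\big),
$$
where $X_i$ is the element of the Lie algebra of $\Orth(V)$ which acts by $x_i\zeta+c\,\partial_{x_i}\partial_{\bar\zeta}$ for a constant $c$. The weights $\pm(k-1)$ do not occur in $\tilde\pi_\infty$, so this vector pairs to zero with $\tilde\pi$. Therefore $f=\overline{\theta(\varphi,\phi)}$ is a non-zero holomorphic cusp form of weight $k+1-n/2$.

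The theta function with $\varphi_\infty=\zeta^k$ is the kernel of the additive lift. Hence the function $h\mapsto\int\theta(g,h;\varphi)f(g)\,dg$ lies in $\mathcal B$. Its inner product with $\phi$ is $\|f\|^2\neq0$.
\end{proof}

\begin{theorem}\label{th:main}
Let $n\geq3$, and let $F$ be a cusp form of weight $k\leq2n/3-1$ on a congruence subgroup of $\SO^+(V)$. Then $F$ is the sum of an additive lift and finitely many harmonic pullbacks of singular forms of weights $w$ with $(n-1)/2\leq w\leq k$. If $k\geq n/2$, the same holds for every modular form on a congruence subgroup which vanishes at the zero-dimensional cusps.
\end{theorem}

\begin{proof}
If $k\leq n/2-1$, then $F=0$. If $k=(n-1)/2$, we apply Theorem \ref{th:critical}. If $k\geq n/2$, then $F$ is a component of a finite sum of elements of constituents $\pi\subset\cM_k(V)$. In case (1) of Proposition \ref{prop:parameter}, $\pi$ contributes an additive lift by Proposition \ref{prop:additive}. In case (2), Theorem \ref{th:criterion} gives $\pi\subset\cP_{k,w}(V)$, and Proposition \ref{prop:ascent} gives $w\geq(n-1)/2$. By Lemma \ref{lem:pullback}, $\pi$ then contributes a sum of harmonic pullbacks.
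\end{proof}

Corollary \ref{cor:L} follows from Propositions \ref{prop:parameter} and \ref{prop:additive}, with $\Pi$ the sum of the blocks which are not long.

\begin{remark}\label{rem:sharp}
Let $n=3d-1$ and $k=2d-1=(2n-1)/3$ with $d\geq2$. Then \eqref{eq:infchar} is the infinitesimal character of $(\Sym^2\tau)[d]$, together with one character if $d$ is odd, where $\tau$ comes from a newform of weight $d$. So the counting argument of Lemma \ref{lem:long} breaks down just above our range. We expect such parameters to give cusp forms for which the conclusion of Theorem \ref{th:main} fails, but we have not constructed them.
\end{remark}

\end{document}
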